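\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\E}{\mathbb E}

\title{Small Ramsey graphs with small cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Ne\v set\v ril--R\"odl theorem with a singly exponential bound: for every graph $H$ of order $n$ there is a graph of order $2^{O(n^9)}$, with the same clique number as $H$, in which every 2-colouring of the edges produces a monochromatic induced copy of $H$. The method uses random fingerprints and works for any number of colours. It also lowers the bound on the Folkman number of $K_k$ from $2^{O(k^3)}$ to $2^{O(k^2)}$.
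\end{abstract}

\section{Introduction}

A graph $G$ is \emph{Ramsey} for $H$ with $r$ colours, written $G\to(H)_r$, if every $r$-colouring of the edges of $G$ produces a monochromatic copy of $H$. (Copies are always induced, and always $r\ge2$.) Ne\v set\v ril and R\"odl~\cite{NR1,NR2}, extending a theorem of Folkman~\cite{Fo}, proved that such a graph $G$ can be found with $\omega(G)=\omega(H)$, where $\omega$ denotes the clique number. We write $F(H;r)$ for the least order of such a graph, and $R(H;r)$ for the least order when there is no condition on $\omega(G)$.

The original constructions bound $F(H;r)$ by a tower whose height grows with the order of $H$. The problem considered here is whether a single exponential suffices.

Two cases of the problem have been much studied. One is that of complete graphs, where $F(K_k;r)$ is the \emph{Folkman number}. R\"odl, Ruci\'nski and Schacht~\cite{RRS} gave the first singly exponential bound. The best bound known to us is that of Balogh and Samotij~\cite[Theorem~1.4]{BS}, namely
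\begin{equation}\label{eqn:bs}
F(K_k;r)\le\bigl(Ckr\,R(K_k;r)\bigr)^{21k^2}\le\exp(C'rk^3\log r).
\end{equation}
The other case arises when the condition on cliques is dropped. Here Arag\~ao, Campos, Dahia, Filipe and Marciano confirmed a conjecture of Erd\H os by proving the following (see also~\cite{BS,Y}).

\begin{prop}[\cite{ACDFM}]\label{prop:induced}
There is a constant $C$ such that $R(H;r)\le r^{Crn}$ for every graph $H$ of order $n$.
\end{prop}

In both cases $G$ comes from a binomial random graph, and this cannot work for $F(H;r)$ in general. If the triangles of $G(N,p)$ are few enough to be deleted, then $p=O(N^{-1/2})$, and so the graph does not even contain $K_{5,5}$. To our knowledge, no tower of bounded height has been shown to bound $F(H;r)$ for all triangle-free $H$. Our main result gives a single exponential for every $H$.

\begin{theorem}\label{thm:main}
There are constants $C$ and $C'$ such that, for every graph $H$ of order $n$,
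$$
F(H;r)\,\le\,R(H;r)^{Cr^4n^8}\,\le\,\exp(C'r^5n^9\log r).
$$
\end{theorem}

A random colouring shows that $F(H;2)\ge2^{\Omega(n)}$ when $H$ is complete, or balanced complete bipartite. So Theorem~\ref{thm:main} is best possible apart from the polynomial in the exponent, which we have not tried to optimize.

The proof uses a small random sample as a fingerprint, as Saxton and Thomason~\cite{ST} do to construct containers for simple hypergraphs. We describe our tool in~\S\ref{sec:finger}. It allows a very large graph that is robustly Ramsey to be replaced by a small one, and in~\S\ref{sec:views} we build a suitable large graph. The same tool, applied to $G(N,p)$ in~\S\ref{sec:folkman}, improves~(\ref{eqn:bs}).

\begin{theorem}\label{thm:folkman}
For all $k\ge3$,
$$
F(K_k;r)\,\le\,\bigl(6r^kR(K_k;r)\bigr)^{11k+20}\,\le\,\exp(Crk^2\log r),
$$
where $C$ is an absolute constant.
\end{theorem}

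We do not determine whether $F(K_k;2)\le2^{O(k)}$.

\section{Random fingerprints}\label{sec:finger}

In~\cite{ST}, an independent set $I$ is described by a small random sample of vertices, some inside $I$ and some outside it. The sample is examined at a level $j$ chosen by a pigeonhole argument, and it determines a container for $I$. We describe an edge colouring in a similar way. The sample records all the colours, and all the non-edges, at a few vertices. In place of a container it determines a prediction for the colour of every other pair.

We use entropy to choose the level. This device is familiar from correlation rounding~\cite{RT}, and Kozma and Samotij~\cite{KS} used it for lower tails of subgraph counts. What matters here is that whole vertices are sampled, rather than separate edges.

Logarithms are natural, and all random variables take finitely many values. We write $\Ent$ for entropy, $I$ for mutual information and $\KL$ for relative entropy. Besides the chain rule, we need three standard facts.
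\begin{itemize}
\item If $P$ is supported on $\mathcal A$, then $\KL(P\|Q)\ge-\log Q(\mathcal A)$.
\item The total variation distance satisfies $d_{TV}(P,Q)\le\sqrt{\KL(P\|Q)/2}$ (Pinsker's inequality).
\item If $Y_0,Z_1,\dots,Z_k$ are independent, then for any $Y$
\begin{equation}\label{eqn:info}
\sum_{i}I\bigl(Z_i;(Y_0,Y)\bigr)\le\Ent(Y).
\end{equation}
\end{itemize}

\begin{defn}
An \emph{array} consists of random variables $v_i$, $i\in[N]$, and $X_e$, $e\in[N]^{(2)}$, whose joint distribution is invariant under permutations of $[N]$. Let $X[W]=(X_e)_{e\subset W}$. For disjoint $U,W\subset[N]$, the \emph{fingerprint} $Y(U,W)$ comprises the $v_i$ with $i\in U\cup W$ and the $X_e$ with $e\subset U\cup W$ and $e\cap U\ne\emptyset$.

Given $U$ and a pair $e$ disjoint from it, let $q_e$ be the conditional distribution of $X_e$ given $Y(U,e)$. Let $Q_W$ be the product of the distributions $q_e$, $e\subset W$.
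\end{defn}

Note that $Q_W$ is determined by $Y(U,W)$. The next theorem says that a rule obeyed by the array is obeyed, with a probability that is not too small, by independent predictions.

\begin{theorem}\label{thm:finger}
Suppose that an array has $\Ent(X_e)\le h$. Let $m\ge2$ and $K\ge1$ be integers with $(K+1)m\le N$. Then there is some $u<Km$ such that the following holds for $U=[u]$ and for every $m$-set $W$ disjoint from $U$. If $X[W]$ always lies in the set $\mathcal A$, then
$$
\E\bigl[-\log Q_W(\mathcal A)\bigr]\le\binom m2\frac hK .
$$
\end{theorem}

The reason is simple. If the other pairs inside $W$ helped to predict $X_e$, then adding $m$ vertices to $U$ would improve the prediction, and such an improvement cannot happen many times.

\begin{proof}
For $0\le u\le N-2$, let $f(u)=\Ent(X_e\mid Y(U,e))$, where $|U|=u$. By invariance this does not depend on $U$ or $e$. The function $f$ is non-increasing and takes values in $[0,h]$. So there is some $u\in\{0,m,\dots,(K-1)m\}$ with $f(u)-f(u+m)\le h/K$.

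Let $Y=Y(U,W)$, and let $P$ be the conditional distribution of $X[W]$ given $Y$. Then
$$
\E\KL(P\|Q_W)=\binom m2f(u)-\Ent(X[W]\mid Y).
$$
Expand the last term by the chain rule, and condition each $X_e$ on all the other pairs inside $W$. The conditioning is then on $Y((U\cup W)\setminus e,e)$. Therefore
$$
\Ent(X[W]\mid Y)\ge\binom m2f(u+m-2)\ge\binom m2f(u+m).
$$
Since $P$ is supported on $\mathcal A$, the theorem follows.
\end{proof}

We next show that a Ramsey property, if robust enough, passes to a small random sample of vertices. Statements of this kind occur in non-deterministic property testing~\cite{LV}; we need one with a polynomial bound. From now until the end of~\S\ref{sec:views}, $H$ is a graph on $[n]$ with at least one edge, Theorem~\ref{thm:main} being trivial otherwise.

\begin{defn}
Let $\mu$ be a probability distribution on the vertices of a graph $G$. A \emph{mixed colouring} of $G$ has two ingredients.
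\begin{itemize}
\item Each vertex $v$ has a distribution $\kappa_v$ on a finite set of \emph{tags}.
\item Each pair of tagged vertices $w=(v,\tau)$, $w'=(v',\tau')$ has weights $q_c(w,w')=q_c(w',w)\ge0$, $c\in[r]$. These sum to $1$ if $vv'\in E(G)$, and to $0$ otherwise.
\end{itemize}
Choose $w_i=(v_i,\tau_i)$, $i\in[n]$, independently, with $v_i\sim\mu$ and $\tau_i\sim\kappa_{v_i}$. The \emph{$H$-density} of the mixed colouring is
$$
\sum_{c=1}^r\E\Bigl[\,\prod_{ij\in E(H)}q_c(w_i,w_j)\prod_{ij\in[n]^{(2)}\setminus E(H)}\mathbf 1\{v_iv_j\notin E(G)\}\Bigr].
$$
\end{defn}

\begin{theorem}\label{thm:sample}
Suppose that every mixed colouring of $(G,\mu)$ has $H$-density at least $\Delta>0$. Then there is a graph $G'$ of order $\lceil4nr/\Delta\rceil^{13}$ with $\omega(G')\le\omega(G)$ and $G'\to(H)_r$.
\end{theorem}

\begin{proof}
Let $a=\lceil4nr/\Delta\rceil$ and $N=a^{13}$. As $\Delta\le1$, we have $a\ge4nr\ge8n$. Choose $v_1,\dots,v_N$ independently from $\mu$, and join $i$ to $j$ in $G'$ if $v_iv_j\in E(G)$. Certainly $\omega(G')\le\omega(G)$.

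Suppose that $G'$ is never Ramsey for $H$. Choose uniformly at random a colouring of $G'$ with no monochromatic copy of $H$. Let $X_e\in[r]$ be the colour of $e$ if $e$ is an edge, and let $X_e=0$ otherwise. This defines an array with $\Ent(X_e)\le\log(r+1)\le r$. Apply Theorem~\ref{thm:finger} with $m=n$ and $K=a^2$, and let $W$ consist of the last $n$ elements of $[N]$. Note that $ur\le a^3$.

Write $\Phi=((v_j)_{j\in U},X[U])$. For $i>u$ let $\tau_i=(X_{ij})_{j\in U}$ and $w_i=(v_i,\tau_i)$. By invariance, $q_{ij}$ is a function of $(\Phi,w_i,w_j)$ that is symmetric in $w_i,w_j$ and is the same for all pairs. So each value of $\Phi$ supplies the weights of a mixed colouring. (Weights conditioned on an event of probability zero are chosen in any permitted way.)

Let $\psi(\Phi,w_W)$ be the $Q_W$-probability that the increasing map $[n]\to W$ gives a monochromatic copy of $H$. Since $\psi\le-\log(1-\psi)$, Theorem~\ref{thm:finger} gives
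\begin{equation}\label{eqn:psi}
\E\psi\le n^2r/a^2\le\Delta/4 .
\end{equation}

The $w_i$ need not be independent, so we enlarge the fingerprint. Let $\Psi_k=(\Phi,w_{u+1},\dots,w_{u+k})$ and $f(k)=\Ent(\tau_N\mid v_N,\Psi_k)$. This function is non-increasing and $f(0)\le ur\le a^3$. Hence there is some $k<a^6n$ with $f(k)-f(k+n)\le a^{-3}$. Put $\Psi=\Psi_k$. Given $\Psi$, let $\kappa_v$ be the conditional distribution of $\tau_N$ given $v_N=v$, chosen arbitrarily if that event is impossible.

Let $P$ be the distribution of $w_W$ given $\Psi$. Let $Q$ be the distribution of $n$ independent vertices drawn from $\mu$ and tagged using $\kappa$. Then
$$
\E\KL(P\|Q)=I(v_W;\Psi)+nf(k)-\Ent(\tau_W\mid v_W,\Psi).
$$
As in the previous proof, $\Ent(\tau_W\mid v_W,\Psi)\ge nf(k+n)$. So the last two terms together contribute at most $na^{-3}\le a^{-2}$.

For the first term, observe that $\Psi$ consists of $v_1,\dots,v_{u+k}$ and at most $u(u+k)$ of the $X_e$. The latter have total entropy at most $ur(u+k)\le2a^{10}$. There are at least $2a^{12}$ disjoint $n$-sets in $[N]\setminus[u+k]$, and by invariance each has the same mutual information with $\Psi$. Thus $I(v_W;\Psi)\le a^{-2}$ by~(\ref{eqn:info}).

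Pinsker's inequality now gives $\E\,d_{TV}(P,Q)\le1/a\le\Delta/4$. Combining this with~(\ref{eqn:psi}), we find a value of $\Psi$ for which the mean of $\psi$ under $Q$ is at most $\Delta/2$. That mean is the $H$-density of a mixed colouring, which is a contradiction.
\end{proof}

\section{Views}\label{sec:views}

The large graph is constructed over a base graph $\Gamma$, which may have big cliques but which has a strengthened Ramsey property. Let $\mathcal H$ denote the family of subsets of $V(\Gamma)$ that induce a copy of $H$. Call $(e,\beta_1,\dots,\beta_r)$ a \emph{clean tuple} if $e$ is an edge of $\Gamma$, each $\beta_c$ is a member of $\mathcal H$ containing $e$, and
$$
\omega\bigl(\Gamma[\beta_1\cup\dots\cup\beta_r]\bigr)\le\omega(H).
$$

\begin{lem}\label{lem:base}
There is a graph $\Gamma$ of order at most $R(H;r)^{11r^2n^2}$ with the following property. For each edge $e$ and colour $c$, let $\mathcal P_{e,c}$ be a family of members of $\mathcal H$ containing $e$. Suppose that no clean tuple has $\beta_c\in\mathcal P_{e,c}$ for all $c$. Then there exist $\beta\in\mathcal H$ and $c\in[r]$ such that $\beta\notin\mathcal P_{e,c}$ for every edge $e$ of $\Gamma[\beta]$.
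\end{lem}

One should think of $\mathcal P_{e,c}$ as the copies of $H$ in which $e$ cannot be given colour~$c$.

\begin{lem}\label{lem:host}
Let $\Gamma$ be a graph of order $g$ with the property in Lemma~\ref{lem:base}. Then there are a graph $G$ with $\omega(G)\le\omega(H)$, and a distribution $\mu$ on $V(G)$, such that every mixed colouring has $H$-density at least $g^{-Cr^2n^6}$. Here $C$ is an absolute constant.
\end{lem}

The main theorem is a direct consequence of these two lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:sample} to the graph given by Lemmas~\ref{lem:base} and~\ref{lem:host}. We obtain $G'\to(H)_r$ of order $g^{O(r^2n^6)}=R(H;r)^{O(r^4n^8)}$ with $\omega(G')\le\omega(H)$. Equality holds because $G'$ contains $H$. The second inequality of the theorem comes from Proposition~\ref{prop:induced}.
\end{proof}

Here is the idea behind Lemma~\ref{lem:host}. A vertex of $G$ is a \emph{view}: a label lying over a vertex of $\Gamma$, together with a list of labels. Two views can be adjacent only if each lists the other and the common part of their lists spans no large clique. This excludes large cliques from $G$.

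Some edges of $G$ have as their common part the union of $r$ copies of $H$. Such an edge must take a single colour for all $r$ copies, and this gives the hypothesis of Lemma~\ref{lem:base}. To apply that lemma, we consider views which all list one whole copy of $\Gamma$. These views need not be adjacent. However, the behaviour of a view within a given copy of $H$ is summarized by a bounded number of bits, and those bits hardly notice a few extra labels in a long list.

The construction resembles Linial's neighbourhood graphs~\cite{Li} and the triangle-free graph of Hubi\v cka~\cite{Hu}. The plan of transferring a colouring to a base Ramsey graph goes back to the partite construction~\cite{NR2}. The summarizing is done by the weak regularity argument of Frieze and Kannan~\cite{FK}.

\begin{proof}[Proof of Lemma~\ref{lem:host}]
Note that $g\ge n\ge2$. Define, in order,
$$
\eta=\frac{g^{-rn}}6,\quad \sigma=\frac\eta g,\qu\delta=\frac{\eta\sigma^{rn}}r,\quad \varepsilon=\eta\delta^{n^2},\quad b=\Bigl\lceil\frac{n^6}{\varepsilon^2}\Bigr\rceil,
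$$
$$
M=\Bigl\lceil\frac1\sigma\Bigl(\frac{n^2g^2rb}{\eta^2}\Bigr)^2\Bigr\rceil,\qquad \theta=\sqrt{\sigma/M}.
$$
Thus $1/\delta=g^{O(r^2n^2)}$, and both $1/\varepsilon$ and $1/\theta$ are $g^{O(r^2n^4)}$. Moreover
\begin{equation}\label{eqn:par}
\theta^2M=\sigma\qquad\mbox{and}\qquad\sqrt{\frac{rb}{\theta M}}\le\frac\eta{ng}.
\end{equation}

\medskip\noindent\emph{The graph.}
Let $\Omega=V(\Gamma)\times[M]$ be the set of \emph{labels}, and let $\pi:\Omega\to V(\Gamma)$ be the projection. The vertices of $G$ are the pairs $(x,A)$ with $x\in A\subset\Omega$; we call $x$ the \emph{root} and $A$ the \emph{list}. Join $(x,A)$ to $(y,A')$ if
$$
x,y\in A\cap A',\qquad \pi(x)\pi(y)\in E(\Gamma)\qquad\mbox{and}\qquad\omega\bigl(\Gamma[\pi(A\cap A')]\bigr)\le\omega(H).
$$
In a clique of $G$ with at least two vertices, every root lies in the lists of the first two vertices. The roots project injectively to a clique of $\Gamma$. So the last condition gives $\omega(G)\le\omega(H)$.

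Throughout, $S$ and $S_\gamma$ denote random subsets of $\Omega$ containing each label independently with probability $\theta$. Let $\mu$ be the distribution of $(x,\{x\}\cup S)$, where $x$ is uniform in $\Omega$. Fix a mixed colouring of $G$. Whenever a vertex $v$ is generated below, it is given a tag drawn independently from $\kappa_v$.

\medskip\noindent\emph{Experiments.}
Let $D\subset V(\Gamma)$. In the \emph{$D$-experiment} we choose, independently for each $\gamma\in D$, a uniform label $x_\gamma\in\pi^{-1}(\gamma)$ and a set $S_\gamma$. We write $x_D=\{x_\gamma:\gamma\in D\}$, and we let $w_\gamma$ be the tagged vertex with root $x_\gamma$ and list $x_D\cup S_\gamma$. The \emph{full experiment} is the case $D=V(\Gamma)$. We shall compare experiments by means of the following claim.

\begin{quote}
$(*)$ For each of at most $n$ vertices $\gamma\in D$, let $\phi_\gamma$ be a function of $(x_D,w_\gamma)$ taking at most $2^{rb}$ values. If an event is determined by $x_D$ and the $\phi_\gamma$, then its probabilities in the $D$-experiment and in the full experiment differ by at most $\eta$.
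\end{quote}

To prove $(*)$, fix $x_D$ and $\gamma$. For $x_D\subset T\subset\Omega$, let $P_T$ be the distribution of $\phi_\gamma$ when $w_\gamma$ has list $T\cup S$. Conditioning on $z\in S$ turns $P_T$ into $P_{T\cup\{z\}}$, and so
$$
\theta\,\KL(P_{T\cup\{z\}}\|P_T)\le I(\mathbf 1\{z\in S\};\phi_\gamma).
$$
By~(\ref{eqn:info}), the right-hand sides sum over $z\in\Omega$ to at most $rb$. Hence, if $z$ is uniform in a fibre of $\pi$, Pinsker's inequality and~(\ref{eqn:par}) give $\E\,d_{TV}(P_{T\cup\{z\}},P_T)\le\eta/(ng)$.

Insert the labels $x_{\gamma'}$, $\gamma'\notin D$, one at a time. We find that $\E\,d_{TV}(P_{x_{V(\Gamma)}},P_{x_D})\le\eta/n$. In either experiment the $\phi_\gamma$ are independent once the roots are given, so summing over $\gamma$ proves $(*)$.

\medskip\noindent\emph{Types.}
Fix $\beta\in\mathcal H$ and a value of $x_\beta$, and consider the $\beta$-experiment conditioned on this value. The $w_\gamma$, $\gamma\in\beta$, are then independent. We shall assign to each possible value of $w_\gamma$ a \emph{type}, consisting of at most $b$ bits. For an edge $e=\gamma\gamma'$ of $\Gamma[\beta]$, write $q_{e,c}=q_c(w_\gamma,w_{\gamma'})$. Let $d_{e,c}$ be the conditional expectation of $q_{e,c}$ given the types of $w_\gamma$ and $w_{\gamma'}$.

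Begin with empty types. Suppose that there are $e$, $c$ and sets $Z,Z'$ with
$$
\bigl|\E\bigl[(q_{e,c}-d_{e,c})\,\mathbf 1\{w_\gamma\in Z\}\,\mathbf 1\{w_{\gamma'}\in Z'\}\bigr]\bigr|>\varepsilon/n^2 .
$$
Then append these two indicators to the respective types. This increases $\sum_{e,c}\E\,d_{e,c}^2$ by more than $\varepsilon^2/n^4$. That sum is at most $n^2$, so the process stops after at most $b$ steps.

When it stops, the displayed expectation has modulus at most $\varepsilon/n^2$ for all $e,c,Z,Z'$. By linearity, the same holds with any $[0,1]$-valued functions in place of the indicators. Now replace $q_{e,c}$ by $d_{e,c}$ one edge at a time, fixing at each step the variables not indexed by an end of that edge. This gives, for every $c$,
\begin{equation}\label{eqn:count}
\E\prod_{e\in E(\Gamma[\beta])}q_{e,c}\ \ge\ \E\prod_{e\in E(\Gamma[\beta])}d_{e,c}\ -\ \varepsilon .
\end{equation}

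Make such a choice of types for every $\beta$ and every value of $x_\beta$. The types for $\beta$, and hence the numbers $d_{e,c}$, are then defined in any $D$-experiment with $D\supset\beta$, because there every list contains $x_\beta$. Say that $\beta$ is \emph{$(e,c)$-poor} if its number $d_{e,c}$ is less than $\delta$. In the $\beta$-experiment, by the definition of conditional expectation,
\begin{equation}\label{eqn:poor}
\E\bigl[q_{e,c}\,\mathbf 1\{\beta\mbox{ is $(e,c)$-poor}\}\bigr]\le\delta .
\end{equation}

\medskip\noindent\emph{Clean tuples are rarely poor.}
Let $(e,\beta_1,\dots,\beta_r)$ be a clean tuple, with $e=\gamma\gamma'$, and let $D=\bigcup_c\beta_c$. Let $\mathcal B$ be the event that $\beta_c$ is $(e,c)$-poor for every $c$. We first bound $\Pr(\mathcal B)$ in the $D$-experiment.

Let $\mathcal G$ be the event that the lists of $w_\gamma$ and $w_{\gamma'}$ intersect in exactly $x_D$. It fails with probability at most $\theta^2gM=\eta$. When it holds, the two vertices are adjacent in $G$, since the tuple is clean, and so $\sum_cq_{e,c}=1$. Writing $\E_D$ for expectation in the $D$-experiment, we have
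\begin{equation}\label{eqn:split}
\E_D\mathbf 1_{\mathcal B}\le\eta+\sum_c\E_D\bigl[\mathbf 1_{\mathcal G}\,q_{e,c}\,\mathbf 1\{\beta_c\mbox{ is $(e,c)$-poor}\}\bigr].
\end{equation}

Fix $c$ and let $k=|D\setminus\beta_c|\le rn$. Consider the $\beta_c$-experiment with $x_{\beta_c}$ given. There are $M^k$ ways to extend $x_{\beta_c}$ to a value of $x_D$. For each of them, the lists of $w_\gamma$ and $w_{\gamma'}$ both contain $x_D$ with probability $\theta^{2k}$. Conditional on this, the pair $(w_\gamma,w_{\gamma'})$ is distributed as in the $D$-experiment with that value of $x_D$. The $M^k$ events that the two lists intersect in exactly $x_D$ are disjoint.

It follows that the left side of~(\ref{eqn:poor}), for $\beta_c$, is at least $(\theta^2M)^k=\sigma^k$ times the $c$th summand in~(\ref{eqn:split}). Consequently
$$
\E_D\mathbf 1_{\mathcal B}\le\eta+r\delta\sigma^{-rn}=2\eta .
$$
The event $\mathcal B$ is determined by $x_D$, the $r$ types of $w_\gamma$ and the $r$ types of $w_{\gamma'}$. So, by $(*)$, it has probability at most $3\eta$ in the full experiment.

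\medskip\noindent\emph{Conclusion.}
There are at most $g^{2+r(n-2)}\le g^{rn}$ clean tuples. So, with probability at least $1/2$ in the full experiment, none of the events $\mathcal B$ occurs. When none occurs, we apply the property of $\Gamma$, taking $\mathcal P_{e,c}$ to be the family of $(e,c)$-poor members of $\mathcal H$ containing $e$. It gives $\beta$ and $c$ such that $\beta$ is not $(e,c)$-poor for any edge $e$ of $\Gamma[\beta]$.

There are at most $rg^n\le g^{rn}$ pairs $(\beta,c)$. Hence some fixed pair has this property with probability at least $g^{-rn}/2=3\eta$. By $(*)$, it has the property with probability at least $2\eta$ in the $\beta$-experiment. Averaging~(\ref{eqn:count}) over $x_\beta$ now yields
$$
\E_\beta\prod_{e\in E(\Gamma[\beta])}q_{e,c}\ge2\eta\delta^{n^2}-\varepsilon=\varepsilon .
$$

Finally, fix an isomorphism from $H$ to $\Gamma[\beta]$, and draw $n$ independent tagged vertices using $\mu$. With probability $g^{-n}\theta^{n(n-1)}$, the projections of their roots realize this isomorphism and every list contains every root. Conditional on this event, the vertices are distributed as in the $\beta$-experiment. Moreover, non-edges of $H$ correspond to non-edges of $\Gamma$, and hence of $G$. The $H$-density is therefore at least $g^{-n}\theta^{n^2}\varepsilon\ge g^{-Cr^2n^6}$.
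\end{proof}

It remains to construct the base graph. We blow up a graph that is Ramsey for $H$ and delete a sparse quasirandom set of edges.

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Let $\Gamma_0\to(H)_r$ have order $t=R(H;r)\ge2$. Take a prime $p$ with $4t^2\le p\le8t^2$, and let $J=\mathbb F_p^{\,2r^2n^2}$. Let $V(\Gamma)=V(\Gamma_0)\times J$, and join $(z,i)$ to $(z',j)$ if $zz'\in E(\Gamma_0)$ and $i\cdot j\ne0$. The order of $\Gamma$ is $t|J|\le t^{11r^2n^2}$.

For independent uniform $i,j\in J$, and functions $f,f':J\to[0,1]$, we have
\begin{equation}\label{eqn:lindsey}
\bigl|\E\,f(i)f'(j)\bigl(\mathbf 1\{i\cdot j=0\}-1/p\bigr)\bigr|\le|J|^{-1/2}=p^{-r^2n^2}.
\end{equation}
This is Lindsey's lemma: expand the indicator in additive characters, and use the fact that each non-trivial character of $i\cdot j$ gives a matrix of norm $|J|^{1/2}$.

Let $e$ be an edge of $\Gamma$, and let $\alpha$ be the vertex set of a copy of $H$ in $\Gamma_0$ that contains the projection of $e$. A \emph{random lift of $\alpha$ through $e$} is obtained from $e$ by giving the other $n-2$ vertices of $\alpha$ independent uniform second coordinates. Let $\rho=t^{-n-2}/4$, and note that $\rho\ge p^{-n}$.

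We claim that each edge $e$ has a colour $c(e)$ such that, for every such $\alpha$, a random lift through $e$ lies in $\mathcal P_{e,c(e)}$ with probability less than $\rho$. Suppose not. Then for each $c$ there is some $\alpha_c$ whose random lift $\beta_c$ lies in $\mathcal P_{e,c}$ with probability at least $\rho$. Take these lifts independently.

Consider the pairs of second coordinates, one from $\beta_c\setminus e$ and one from $\beta_{c'}\setminus e$, where $c<c'$. There are $L\le r^2n^2/2$ such pairs. We estimate the probability that all $L$ pairs are orthogonal and that $\beta_c\in\mathcal P_{e,c}$ for all $c$. Replace the $L$ indicators of orthogonality by $1/p$, one at a time. At each step, no other factor involves both coordinates of the pair concerned, so~(\ref{eqn:lindsey}) applies. The probability is therefore at least
$$
\rho^rp^{-L}-Lp^{-r^2n^2}>0,
$$
because $\rho^r\ge p^{-rn}$, $L<p^{rn}$ and $2rn\le r^2n^2/2$.

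For such an outcome, $\Gamma$ has no edges between $\beta_c\setminus e$ and $\beta_{c'}\setminus e$ when $c\ne c'$. So every clique in $\bigcup_c\beta_c$ lies within one $\beta_c$, and the tuple is clean. This contradicts the hypothesis and proves the claim.

Now lift the whole of $\Gamma_0$ by giving its vertices independent uniform second coordinates. The probability that some two coordinates are orthogonal is at most $\binom t2\,2/p\le1/4$. There are at most $t^{n+2}$ ways to choose a copy $\alpha$ and one of its edges. For each choice, the probability that the edge lifts to an edge $e$ of $\Gamma$, with $\alpha$ lifting to a member of $\mathcal P_{e,c(e)}$, is less than $\rho$. These probabilities sum to at most $1/4$.

So some lift induces a copy of $\Gamma_0$ in which no copy of $H$ belongs to $\mathcal P_{e,c(e)}$ for any of its edges $e$. Colour each edge $e$ of this lift with $c(e)$. A monochromatic copy of $H$, together with its colour, gives the required $\beta$ and $c$.
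\end{proof}

\section{Folkman numbers}\label{sec:folkman}

For cliques we use $G(N,p)$, as was done in~\cite{RRS,BS}. The gain over~(\ref{eqn:bs}) has a simple source. Sampling edges at rate $s$ multiplies the number of copies of $K_k$ by $s^{\binom k2}$, but sampling vertices at that rate, as Theorem~\ref{thm:finger} does, multiplies it only by $s^k$.

We need Janson's inequality~\cite{Ja}. Let the elements of a finite set be selected independently. Let $(E_T)$ be a finite family of non-empty subsets, not necessarily distinct, and let $A_T$ be the event that all of $E_T$ is selected. Put $\Lambda=\sum_T\Pr(A_T)$ and $\Lambda'=\sum\Pr(A_T\cap A_{T'})$, the second sum being over ordered pairs with $E_T\cap E_{T'}\ne\emptyset$, including those with $T=T'$. Then the probability that no $A_T$ occurs is at most $\exp(-\Lambda^2/(2\Lambda'))$.

\begin{proof}[Proof of Theorem~\ref{thm:folkman}]
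Let $R=R(K_k;r)$. The second inequality follows from the classical bound $R\le r^{rk}$. For the first, put
$$
a=6r^kR,\qquad p=a^{-22},\qquad m=a^{11k+13},\qquad N=a^7m .
$$
Note that $a\ge6rkR$ and $a\ge288$. Suppose that no $K_{k+1}$-free graph of order $N$ is Ramsey for $K_k$.

Let $G=G(N,p)$. Put $X_e=0$ if $e\notin G$, and $X_e=*$ if $e$ lies in a $K_{k+1}$ of $G$. The remaining edges form a $K_{k+1}$-free graph. Choose uniformly at random an $r$-colouring of them with no monochromatic $K_k$, and let $X_e$ be the colour of $e$. This defines an array, with constant $v_i$, for which
$$
\Ent(X_e)\le p\bigl(1+\log((r+1)/p)\bigr)\le pa
\quad\mbox{and}\quad
\Pr(X_e=*)\le p\bigl(Np^{(k+2)/2}\bigr)^{k-1}\le pa^{-2}.
$$
Apply Theorem~\ref{thm:finger} with $K=a^3$, so that $u\le N/a^4$. Let $\mathcal A$ be the event that $X[W]$ has no $K_k$ in a single colour from $[r]$. Then
\begin{equation}\label{eqn:upper}
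\E\bigl[-\log Q_W(\mathcal A)\bigr]\le pm^2/(2a^2) .
\end{equation}

We show that most predictions give substantial weight to some colour. The variables $X_{e'}$ with $e'\cap U\ne\emptyset$ have total entropy at most $uNpa$, and they determine each $Y(U,e)$. There are at least $N^2/4$ pairs $e$ disjoint from $U$, and their indicators $\mathbf 1\{e\in G\}$ are independent. By~(\ref{eqn:info}) and invariance, for each such $e$,
$$
I\bigl(\mathbf 1\{e\in G\};Y(U,e)\bigr)\le4upa/N\le4pa^{-3}.
$$
The left side is the expected relative entropy of a Bernoulli variable with mean $1-q_e(0)$ from one with mean $p$. This relative entropy is at least $p/8$ whenever $1-q_e(0)\le p/2$. So that inequality holds with probability at most $32a^{-3}$. By Markov's inequality, $q_e(*)>p/4$ with probability at most $4a^{-2}$.

Put $p'=p/(4r)$, and call $e$ \emph{good} if $q_e(c)\ge p'$ for some $c\in[r]$. We have shown that $e$ fails to be good with probability at most $5a^{-2}\le R^{-2}$. Let $\nu$ be the proportion of $R$-subsets of $W$ in which every pair is good. Then $\E\nu\ge1/2$.

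Fix the fingerprint $Y(U,W)$. By the definition of $R$, each of these $R$-sets $T$ contains a $k$-set $S_T$ on whose pairs $q_e(c)\ge p'$, for a single colour $c$. Some colour $c$ serves for a family $\mathcal T$ of at least $(\nu/r)\binom mR$ sets $T$. Under $Q_W$, the pairs within the sets $S_T$, $T\in\mathcal T$, receive colour $c$ independently, each with probability at least $p'$. In bounding $Q_W(\mathcal A)$ from above we may take these probabilities to be exactly $p'$.

Apply Janson's inequality with $E_T=S_T^{(2)}$. A given $j$-set lies in at most $(R/m)^j\binom mR$ sets $T$. Writing $z=kR/m$, we obtain $\Lambda^2/\Lambda'\ge\nu/(r\Theta)$, where
$$
\Theta=\sum_{j=2}^kz^j\,p'^{\,-\binom j2}\le\frac{z^2}{p'}\sum_{j=2}^k\bigl(z\,p'^{\,-(k+1)/2}\bigr)^{j-2}\le\frac{2z^2}{p'} .
$$
The last step holds because $z\,p'^{\,-(k+1)/2}=kR(4r)^{(k+1)/2}/a^2\le1/2$. Therefore
$$
\E\bigl[-\log Q_W(\mathcal A)\bigr]\ge\frac{p'\,\E\nu}{4rz^2}\ge\frac{pm^2}{32r^2k^2R^2}\ge\frac{pm^2}{a^2},
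$$
contrary to~(\ref{eqn:upper}). Hence $F(K_k;r)\le N=a^{11k+20}$.
\end{proof}

\end{document}
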